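\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\hP}{\widehat{\mathbb{P}}}
\newcommand{\hE}{\widehat{\mathbb{E}}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\jb}[1]{\langle#1\rangle}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
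\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\TV}{d_{\mathrm{TV}}}

\title[Cutoff under a common noise]{Relative entropy and cutoff for diffusions
stirred by a common noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the time at which an incompressible stochastic flow mixes a point source
with small diffusivity $\kappa$. Conditionally on the flow, the relative entropy
falls linearly from $\frac d2\log(1/\kappa)$, at a rate $h$ equal to the sum of
the positive Lyapunov exponents. The total variation distance to equilibrium has
a cutoff at time $\frac{d}{2h}\log(1/\kappa)$. This holds in every dimension
$d\ge2$ and covers the smooth Kraichnan model with an arbitrary steady mean flow.
Earlier results for such flows give the order $\log(1/\kappa)$ only. The proof
uses a cancellation of the common noise like the one in the conditional relative
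entropy, which Nikolaev~\cite{Nik24} used for mean-field limits.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We prove a cutoff for the diffusion
\begin{equation}\label{eq:sde}
\dd X_t=u(X_t)\dd t+\sum_k\nu_k(X_t)\circ\mathrm{d}W^k_t+\sqrt{2\kappa}\dd B_t,
\qquad X_0=x_0,
\end{equation}
on the torus $\T^d$, conditionally on the common noise $W$, in the limit where
the intensity $\kappa$ of the idiosyncratic noise $B$ tends to zero. The vector
fields $u,\nu_k$ are smooth and divergence free. The conditional density $\rho_t$
of $X_t$ given $W$ solves the advection--diffusion equation
\begin{equation}\label{eq:spde}
\dd\rho_t+u\cdot\nabla\rho_t\dd t+\sum_k\nu_k\cdot\nabla\rho_t\circ\mathrm{d}W^k_t
=\kappa\Delta\rho_t\dd t,\qquad\rho_0=\delta_{x_0}.
\end{equation}
It describes a drop of dye in a randomly stirred fluid. The standard example is
the Kraichnan model~\cite{Kra68} with a smooth velocity field.

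Without stirring, the dye needs a time of order $1/\kappa$ to become uniform.
Chaotic stirring shortens this to a time of order $\log(1/\kappa)$, by a
well-developed theory of enhanced dissipation~\cite{BBP21,GY21,CIS24}. That
theory leaves two questions open. What is the constant in front of the
logarithm? And is the transition abrupt, as in the cutoff phenomenon for Markov
chains~\cite{Dia96}? Liang and West~\cite{LW08} reported numerical evidence for
cutoffs in chaotic advection. To our knowledge, neither question has been
answered for a smooth nonlinear flow. We answer both for~\eqref{eq:spde}, under
an ellipticity condition on the common noise.

\subsection{Our contribution}
Let $\lambda_1\ge\dots\ge\lambda_d$ be the Lyapunov exponents of the flow
obtained by setting $\kappa=0$, and write
\[
h=\sum_{i}\max(\lambda_i,0),\qquad \ell=\log(1/\kappa),\qquad s_*=\frac{d}{2h}.
\]

Our first result is the profile of the conditional relative entropy.
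Theorem~\ref{thm:entropy} states that
\[
\frac1\ell\int_{\T^d}\rho_{s\ell}\log\rho_{s\ell}\dd y\longrightarrow
\Big(\frac d2-hs\Big)_+\qquad\text{in }L^1(\P),\text{ for every }s>0 .
\]
Thus entropy is produced at the constant rate $h$ until none is left to produce.
This continues long after the dye has reached the scale of the torus and folded
back on itself.

Our second and main result is the cutoff. Theorem~\ref{thm:cutoff} states that,
in probability,
\[
\frac12\norm{\rho_{s\ell}-1}_{L^1}\longrightarrow
\begin{cases}1,&s<s_*,\\0,&s>s_*.\end{cases}
\]

Finally, Theorem~\ref{thm:fixed} shows that the energy of a fixed initial datum
in $L^2$ also has a cutoff, at the earlier time $\ell/(2|\lambda_d|)$. A point
source takes exactly twice as long in dimension two. It takes exactly three
times as long in dimension three when $u=0$.

Corollary~\ref{cor:fisher} uses an observation of Nikolaev~\cite{Nik24}. Once the laws are
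conditioned on a divergence-free common noise, this noise drops out of the
evolution of the relative entropy, and estimates for the idiosyncratic problem
can be applied to each realization. In~\cite{Nik24} this makes the exponential
law of large numbers of Jabin and Wang~\cite{JW18} available under common noise.
Here the analogous cancellation in $L^2$ gives a deterministic bound $\log\rho_t\le\frac d2\ell+C$ for $t\ge1$,
and moving with the flow reduces the motion over a short time to a conditionally
Gaussian one. We also need the multiplicative ergodic theorem.

The difficulty is to show that overlaps do not slow down the production of
entropy. To this end we draw two paths with the same common noise and the same
endpoint. We prove that they either stay within distance about $\sqrt\kappa$ of
each other, or separate to an almost macroscopic distance. Pairs of the first
kind contribute about $\kappa^{-d/2}e^{-ht}$ to the density at the endpoint.
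After the time $s_*\ell$, pairs of the second kind contribute at most $1+o(1)$.

\subsection{Related literature}
Almost sure exponential mixing by stochastic flows goes back to Dolgopyat,
Kaloshin and Koralov~\cite{DKK04}. Dissipation on the time scale $\log(1/\kappa)$
was proved by Bedrossian, Blumenthal and Punshon-Smith~\cite{BBP21} for
stochastic Navier--Stokes velocities, and by Gess and Yaroslavtsev~\cite{GY21}
for the Kraichnan model. Cooperman, Iyer and Son~\cite{CIS24} bound mixing times
by a Harris theorem, and Seis~\cite{Sei23} proves logarithmic lower bounds for
general regular flows. The constants in the upper and lower bounds do not match.
All the upper bounds rely on the motion of two points. We use it too, with a
Lyapunov function in the spirit of Baxendale and Stroock~\cite{BS88}.

The closest sharp result that we know is due to Fannjiang and
Wo{\l}owski~\cite{FW03}. For linear automorphisms of the torus, they identify the
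constant in the dissipation time through the Kolmogorov--Sinai entropy per
dimension, using Fourier analysis and arithmetic. For nonlinear Anosov maps, the
logarithmic order is obtained in~\cite{FNW04}. The time $\ell/(2|\lambda_d|)$ for
fixed data is the one predicted by Batchelor's argument~\cite{Bat59}. Zurek and
Paz~\cite{ZP94} argued that a chaotic system with weak noise produces entropy at
the rate $h$, whatever the strength of the noise. Corollary~\ref{cor:fisher}
proves a classical version of this prediction for~\eqref{eq:sde}.

Cutoff at an entropic time is known for several discrete
chains~\cite{BCS19,EV21,BP23}, and discarding atypical paths before taking
moments is a standard device there. Our covering argument is modelled on Ruelle's
inequality~\cite{Rue78}. Our estimate for close pairs plays the role of the bound
on dynamical balls in Ma\~n\'e's proof of Pesin's formula~\cite{Man81}; see
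also~\cite{LY88} for random maps. For recent work on entropy and common noise in
mean-field limits we refer to~\cite{dS26}.

\smallskip
\noindent\textbf{Organization of the paper:}
Section~\ref{sec:setting} fixes the assumptions and the notation.
Section~\ref{sec:reduction} removes the common noise. Section~\ref{sec:lower}
bounds the entropy from below. Section~\ref{sec:two} studies two particles in the
same flow, and Section~\ref{sec:upper} uses them to bound the entropy from above.
The cutoff is proved in Section~\ref{sec:cutoff}. The appendix checks our
assumption for the Kraichnan model.

\section{Setting}\label{sec:setting}

Let $\T^d=\R^d/\Z^d$ with $d\ge2$, and let $|z|$ be the distance from $z$ to the
origin. We lift points, paths and maps to $\R^d$ when convenient. Matrices and
higher derivatives carry the operator norm. Unless stated otherwise, the
constants $c,C>0$ depend only on $d$, $u$ and $(\nu_k)$. We always take
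$\kappa\in(0,1)$ and $\ell=\log(1/\kappa)$. Limits as $\kappa\to0$ are uniform in
$x_0$, and \emph{with high probability} means with probability tending to one in
this limit.

\subsection{Probability setting}
Let $W=(W^k)$ be a finite or countable family of independent standard Brownian
motions. Let $B,B'$ be $d$-dimensional Brownian motions, independent of each
other and of $W$.

\begin{assumption}\label{ass}
\begin{enumerate}[(i)]
\item The fields $u,\nu_k\colon\T^d\to\R^d$ are smooth and divergence free, and
$\sum_k\norm{\nu_k}_{C^n}^2<\infty$ for every $n$.
\item There is $c>0$ such that, for all $x,z\in\T^d$ and $\xi,\zeta\in\R^d$,
\begin{equation}\label{eq:ell}
\sum_k\big|\nu_k(x)\cdot\xi+(\nu_k(x+z)-\nu_k(x))\cdot\zeta\big|^2
\ge c\big(|\xi|^2+|z|^2|\zeta|^2\big).
\end{equation}
\end{enumerate}
\end{assumption}

\begin{remark}
Assumption~\ref{ass} is in force throughout. Condition~\eqref{eq:ell} says that
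the noise felt by two particles degenerates only as they meet, and only linearly.
Finitely many Fourier modes of arbitrarily small amplitude suffice, see
Lemma~\ref{lem:kraichnan}. The assumption also holds for the \emph{reversed
system}, in which $u$ is replaced by $-u$.
\end{remark}

We use the following facts from~\cite[Chapter~4]{Kun90}. For $\kappa=0$,
equation~\eqref{eq:sde} generates a flow $\phi_{s,t}$ of smooth volume-preserving
diffeomorphisms with stationary independent increments. Write $\phi_t=\phi_{0,t}$
and $J_t(y)=D\phi_t(y)$. The variable $\sup_{t\le1}\norm{J_t}_{C^1}$ has finite
moments. For fixed $t$, the map $\phi_t^{-1}$ has the law of the time-$t$ flow of
the reversed system.

\subsection{Lyapunov exponents}
By~\eqref{eq:ell} with $\zeta=0$, the diffusion $\phi_t(y)$ is uniformly
elliptic. So it is ergodic, and the density of $\phi_1(y)$ is bounded uniformly
in $y$. The multiplicative ergodic theorem~\cite{Arn98,Kif86} yields constants
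$\lambda_1\ge\dots\ge\lambda_d$, with sum zero, such that for almost every
$(y,W)$ there is an orthonormal basis $(v_i)$ with
$t^{-1}\log|J_t(y)v_i|\to\lambda_i$. Put $\Lambda=\operatorname{diag}(\lambda_i)$.
Since $\det J_t=1$, this means that
\begin{equation}\label{eq:met}
J_t(y)=O_te^{t\Lambda}U,\qquad U\text{ orthogonal},\qquad
\log\norm{O_t^{\pm1}}=o(t).
\end{equation}
We set $h=\sum_i\max(\lambda_i,0)$.

If $y$ is uniform and independent of $W$, then so is $\phi_t(y)$. Hence
$J_t(y)^{-1}=D\phi_t^{-1}(\phi_t(y))$ has the law of the Jacobian of the reversed
system. The top exponent of the reversed system is therefore $|\lambda_d|$.

\subsection{Relative entropy and information}
For a positive probability density $\rho$ on $\T^d$ we write
\[
\cH(\rho)=\int\rho\log\rho,\qquad\cI(\rho)=\int\frac{|\nabla\rho|^2}{\rho},
\qquad\TV(\rho)=\int(\rho-1)_+ .
\]
These are the relative entropy, the Fisher information and the total variation
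distance with respect to the uniform law. The conditional density $\rho_t$ of
$X_t$ given $W$ is positive, as we check below. We study it through
\[
R_t=\rho_t(X_t).
\]
Directly from the definitions,
\begin{equation}\label{eq:R}
\cH(\rho_t)=\E[\log R_t\mid W],\qquad
\E[\TV(\rho_t)]=\E[(1-1/R_t)_+],\qquad \E[1/R_t]=1 .
\end{equation}

\section{Reduction to the idiosyncratic noise}\label{sec:reduction}

We begin with the cancellation of the common noise. For the relative entropy it
is the one found in~\cite{Nik24}. We derive it by moving with the flow, which
treats all entropies at once and gives a representation that we need later.

\begin{proposition}\label{prop:cancel}
The process $Y_t=\phi_t^{-1}(X_t)$ solves
\begin{equation}\label{eq:Y}
\dd Y_t=\sqrt{2\kappa}\,J_t(Y_t)^{-1}\dd B_t
+\kappa(\Delta\phi_t^{-1})(\phi_t(Y_t))\dd t .
\end{equation}
Given $W$, the process $X$ is Markov. Its transition densities $p_{s,t}(x,y)$ are
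positive, smooth in $(x,y)$, of mass one in each variable, and depend only on the
increments of $W$ in $[s,t]$. Almost surely,
\begin{align}
\frac{\mathrm d}{\mathrm dt}\cH(\rho_t)&=-\kappa\,\cI(\rho_t)&&\text{for }t>0,
\label{eq:dissipation}\\
p_{s,t}(x,y)&\le C\kappa^{-d/2}&&\text{for }t-s\ge1.\label{eq:nash}
\end{align}
\end{proposition}

\begin{proof}
The inverse flow solves
$\mathrm d\phi_t^{-1}+D\phi_t^{-1}(u\dd t+\sum_k\nu_k\circ\mathrm dW^k_t)=0$, so
the It\^o--Wentzell formula gives~\eqref{eq:Y}. As $B$ is independent of $W$, we
may freeze $W$. Then $Y$ has the generator
\[
f\mapsto\kappa\,\Delta(f\circ\phi_t^{-1})\circ\phi_t
=\kappa\,\nabla\cdot(J_t^{-1}J_t^{-\mathrm T}\nabla f),
\]
where the equality holds because $\phi_t$ preserves volume. This operator is
symmetric and elliptic, with coefficients that are smooth in space and H\"older
in time. Its fundamental solution is positive, smooth in both space variables,
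and of mass one in each. Composing with the flow gives $p_{s,t}$. The solution
of~\eqref{eq:sde} started at time $s$ depends only on the later increments of the
noises, which gives the claim about $W$.

Let $v_t=\rho_t\circ\phi_t$ be the density of $Y_t$, so that
$J_t^{-\mathrm T}\nabla v_t=(\nabla\rho_t)\circ\phi_t$. For
$\Phi\in C^2(0,\infty)$ we obtain
\[
\frac{\mathrm d}{\mathrm dt}\int\Phi(\rho_t)
=\frac{\mathrm d}{\mathrm dt}\int\Phi(v_t)
=-\kappa\int\Phi''(v_t)|J_t^{-\mathrm T}\nabla v_t|^2
=-\kappa\int\Phi''(\rho_t)|\nabla\rho_t|^2 .
\]
The choice $\Phi(a)=a\log a$ gives~\eqref{eq:dissipation}. The choice
$\Phi(a)=(a-1)^2$ lets us run Nash's argument~\cite{Nas58} for each $W$. Indeed,
$N(t)=\norm{\rho_t-1}_{L^2}^2$ satisfies $N'\le-c\kappa N^{1+2/d}$ by Nash's
inequality, and so $N(t)\le C(\kappa t)^{-d/2}$. The same computation applies to
any starting time, and to the backward variable. Now~\eqref{eq:nash} follows from
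the Chapman--Kolmogorov equation at time $(s+t)/2$ and the Cauchy--Schwarz
inequality.
\end{proof}

Next we linearize~\eqref{eq:Y} on a block of time $[0,\tau]$. Let $X$ start at
$x\in\R^d$, and choose a \emph{base point} $y\in\R^d$. With $J_t=J_t(y)$, define
\[
G=\sqrt2\,J_\tau\int_0^\tau J_t^{-1}\dd B_t,\qquad
\Sigma=2\int_0^\tau(J_\tau J_t^{-1})(J_\tau J_t^{-1})^{\mathrm T}\dd t,
\]
and define the error $\cE$ by
\begin{equation}\label{eq:lin}
X_\tau=\phi_\tau(y)+J_\tau(x-y)+\sqrt\kappa\,G+\cE .
\end{equation}
Given $W$, the vector $G$ is centered Gaussian with covariance $\Sigma$.

\begin{lemma}\label{lem:block}
There is $K\ge1$ such that the following bounds hold with probability tending to
one as $\tau\to\infty$, uniformly in $x,y$ and $\kappa$:
\begin{gather}
\norm{D\phi_\tau}_{C^1}\le e^{K\tau},\qquad
\norm{(D\phi_\tau)^{-1}}_{L^\infty}\le e^{K\tau},\qquad
|X_\tau-\phi_\tau(x)|\le\sqrt\kappa\,e^{K\tau},\label{eq:crude}\\
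|\cE|\le e^{K\tau}(\kappa+|x-y|^2).\label{eq:error}
\end{gather}
\end{lemma}

\begin{proof}
The variables $M_n=1+\sup_{n\le t\le n+1}\norm{D\phi_{n,t}}_{C^1}$ are
independent and identically distributed, and $\E[\log M_0]<\infty$. Applying the
chain rule to $\phi_{n,t}=\phi_{n+1,t}\circ\phi_{n,n+1}$ repeatedly, we get
$\sup_{t\le\tau}\norm{D\phi_t}_{C^1}\le\prod_{n\le\tau}CM_n^2$. By the law of
large numbers, this is at most $e^{C\tau}$ with probability tending to one.

Fix such a $W$. By Cramer's rule, $(D\phi_t)^{-1}$, its gradient and
$\Delta\phi_t^{-1}$ are bounded by $e^{C\tau}$ for $t\le\tau$. Put
$r^2=\kappa+|x-y|^2$. Then~\eqref{eq:Y} and It\^o's isometry give, for
$t\le\tau$,
\[
\E\big[|Y_t-x|^2\mid W\big]\le e^{C\tau}\kappa,\qquad
\E\Big[\Big|Y_\tau-x-\sqrt{2\kappa}\int_0^\tau J_t(y)^{-1}\dd B_t\Big|
\Bigm|W\Big]\le e^{C\tau}\sqrt\kappa\,r .
\]
The first bound yields
$\E[|X_\tau-\phi_\tau(x)|\mid W]\le e^{C\tau}\sqrt\kappa$. Expanding
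$X_\tau=\phi_\tau(Y_\tau)$ around $y$ and using both bounds, we find
$\E[|\cE|\mid W]\le e^{C\tau}r^2$. Markov's inequality finishes the proof.
\end{proof}

\begin{definition}
The base point $y$ is \emph{$(\tau,\epsilon)$-regular} if
\begin{gather}
\big|\log\norm{J_\tau}-\lambda_1\tau\big|\le\epsilon\tau,\qquad
\norm{\Sigma^{1/2}}\le e^{(\lambda_1+\epsilon)\tau},\label{eq:reg1}\\
\big|\tfrac12\log\det\Sigma-h\tau\big|\le\epsilon\tau,\qquad
\norm{\Sigma^{-1/2}}\le e^{\epsilon\tau},\qquad
\norm{\Sigma^{-1/2}J_\tau}\le e^{\epsilon\tau},\label{eq:reg2}\\
|J_{\tau/2}v|^2\le e^{\epsilon\tau}|v|\,|J_\tau v|\quad\text{for all }v\in\R^d.
\label{eq:reg3}
\end{gather}
\end{definition}

\begin{lemma}\label{lem:regular}
For every $\epsilon>0$, the probability that $y$ is $(\tau,\epsilon)$-regular
tends to one as $\tau\to\infty$, uniformly in $y$.
\end{lemma}

\begin{proof}
Apply~\eqref{eq:met} to the flow after time $1$ at the point $\phi_1(y)$, whose
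density is bounded, and absorb $J_1(y)$ into $U$. This gives
$J_t=O_te^{t\Lambda}U$ with $U$ invertible, where
\[
\mu=1+\log\tau+\max_\pm\log\norm{U^{\pm1}}
+\sup_{t\le\tau}\max_\pm\log\norm{O_t^{\pm1}}
\]
satisfies $\mu/\tau\to0$ in probability, uniformly in $y$.

Let $D=\operatorname{diag}(e^{\tau\max(\lambda_i,0)})$ and $\Gamma=O_\tau D$. We
have $J_\tau J_t^{-1}=O_\tau e^{(\tau-t)\Lambda}O_t^{-1}$, and
$cD^2\le\int_0^\tau e^{2t\Lambda}\dd t\le\tau D^2$ for $\tau\ge1$. Therefore
\[
e^{-C\mu}\,\Gamma\Gamma^{\mathrm T}\le\Sigma\le e^{C\mu}\,\Gamma\Gamma^{\mathrm T}.
\]
Moreover, $\det D=e^{h\tau}$, $\norm{\Gamma^{-1}}\le e^{\mu}$ and
$\norm{\Gamma^{-1}J_\tau}=\norm{D^{-1}e^{\tau\Lambda}U}\le e^{\mu}$. This proves
\eqref{eq:reg1} and~\eqref{eq:reg2}. Finally, the Cauchy--Schwarz inequality
gives $|e^{\tau\Lambda/2}Uv|^2\le|Uv|\,|e^{\tau\Lambda}Uv|$, which
proves~\eqref{eq:reg3}.
\end{proof}

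\begin{remark}\label{rem:blocks}
By independence of increments, both lemmas apply on any block $[t,t+\tau]$, with
$x=X_t$ and with a base point determined by the past. We keep the notation
$J,G,\Sigma,\cE$ there. If $[0,s\ell]$ is cut into a fixed number of equal
blocks, their length tends to infinity as $\kappa\to0$. The conclusions then hold
on all blocks at once with high probability.
\end{remark}

\section{Lower bound on the relative entropy}\label{sec:lower}

The dye cannot spread faster than the flow stretches it. We make this precise by
counting cells of side about $\sqrt\kappa$.

\begin{proposition}\label{prop:lower}
For all $s,\theta>0$, we have $\log R_{s\ell}\ge(\frac d2-hs-\theta)\ell$ with
high probability.
\end{proposition}

\begin{proof}
Let $t=s\ell$ and $\tau=t/n$ for an integer $n\ge4Ks$, so that
$e^{K\tau}\le\kappa^{-1/4}$. Fix $\epsilon>0$. Partition $\T^d$ into cubes of
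side $1/\lceil\kappa^{-1/2}\rceil$, which we call cells.

Consider the block $[j\tau,(j+1)\tau]$ and a cell with center $y$. If $y$ is
$(\tau,\epsilon)$-regular, the \emph{successors} of this cell are the cells
contained in the projection to $\T^d$ of
\begin{equation}\label{eq:ellipsoid}
\phi_{j\tau,(j+1)\tau}(y)
+\big\{v:|\Sigma^{-1/2}v|\le(2+2\sqrt d)\sqrt\kappa\,e^{\epsilon\tau}\big\}.
\end{equation}
Otherwise the cell has no successors. The successors are determined by $W$.
By~\eqref{eq:reg2} and a comparison of volumes, there are at most
$Ce^{(h+(d+1)\epsilon)\tau}$ of them. Let $A$ be the union of the cells reached
in $n$ steps from the cell of $x_0$. Its volume satisfies
\[
|A|\le C^n\kappa^{d/2}e^{(h+(d+1)\epsilon)t}.
\]

Now take the center of the cell of $X_{j\tau}$ as base point. With high
probability, on every block, this point is regular, $|\cE|\le\sqrt\kappa$, and the
standard Gaussian vector $\Sigma^{-1/2}G$ has norm at most $e^{\epsilon\tau}$.
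Cells have diameter at most $\sqrt{d\kappa}$. So~\eqref{eq:lin}
and~\eqref{eq:reg2} show that the cell of $X_{(j+1)\tau}$ lies
in~\eqref{eq:ellipsoid}. Hence $X_t\in A$ with high probability. Since $A$ depends
only on $W$,
\[
\P(R_t\le a)\le\P(X_t\notin A)+a\,\E|A|.
\]
Take $\log a=(\frac d2-hs-\theta)\ell$ and $\epsilon<\theta/((d+1)s)$.
\end{proof}

\section{Two particles in the same flow}\label{sec:two}

Let $X'$ solve~\eqref{eq:sde} with the same $W$ and with $B'$ in place of $B$,
and put $Z=X'-X$. Then $(X,Z)$ is a diffusion on $\T^{2d}$. We write $w=(x,z)$
for its state, $P_t$ for its semigroup and $q_t(w,w')$ for its transition
density. Lebesgue measure is invariant, and the transition density of the
reversed system is $q^*_t(w,w')=q_t(w',w)$. For $t\ge1$ we have
\begin{equation}\label{eq:q}
q_t\big((x,z),(y,z')\big)=\E\big[p_{0,t}(x,y)\,p_{0,t}(x+z,y+z')\big].
\end{equation}
This holds at every point, since the right-hand side is continuous
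by~\eqref{eq:nash}.

Fix a smooth function $\varrho$ on $\T^d$ that is comparable to $|z|^2$ and equal
to it for $|z|\le\frac14$. Put $\jb z=(\kappa+\varrho(z))^{1/2}$. As all fields
are divergence free, the generator of $(X,Z)$ is
$\nabla\cdot(\mathsf A\nabla)+\mathsf b\cdot\nabla$. Here
$\mathsf b=(u(x),u(x+z)-u(x))$ is divergence free. The quadratic form $\mathsf A$
is half the left-hand side of~\eqref{eq:ell} plus
$\kappa(|\xi-\zeta|^2+|\zeta|^2)$. Consequently,
\begin{equation}\label{eq:A}
c\big(|\xi|^2+\jb z^2|\zeta|^2\big)\le(\xi,\zeta)\cdot\mathsf A(\xi,\zeta)
\le C\big(|\xi|^2+\jb z^2|\zeta|^2\big).
\end{equation}

\begin{lemma}\label{lem:kernel}
There are $C,\gamma>0$, independent of $\kappa$, such that
\begin{align}
q_t\big((x,z),w'\big)&\le C\jb z^{-d}&&\text{for }t\ge1,\label{eq:qbound}\\
\Big\lVert P_tf-\int f\Big\rVert_{L^2}&\le e^{-\gamma t}\norm f_{L^2}
&&\text{for }t\ge0.\label{eq:gap}
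\end{align}
\end{lemma}

\begin{proof}
The function $v(t,w)=q_t(w,w')$ is a nonnegative solution of the backward
equation, with $\int v\dd w=1$. Fix $\bar w=(\bar x,\bar z)$ and consider the box
$|x-\bar x|<c_0$, $|z-\bar z|<c_0\jb{\bar z}$, with $c_0$ small. On this box
$\jb z$ is comparable to $\jb{\bar z}$. Rescale $z-\bar z$ by $\jb{\bar z}$.
By~\eqref{eq:A}, the equation becomes uniformly parabolic with bounded
coefficients, uniformly in $\bar w$ and $\kappa$. The parabolic Harnack
inequality~\cite{Mos64,AS67} bounds $v(t,\bar w)$ by $C$ times the infimum of
$v(t+1,\cdot)$ on the box of half the size. That box has volume at least
$c\jb{\bar z}^d$, which proves~\eqref{eq:qbound}.

For $g\in C^1_c(\R^d)$, the identity $d\int g^2=-2\int g\,z\cdot\nabla g$ gives
Hardy's inequality $\int g^2\le\frac4{d^2}\int|z|^2|\nabla g|^2$. Now let
$g\in C^1(\T^d)$, and let $\bar g$ be its mean on the connected set
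$\{|z|>\frac18\}$. Apply Hardy's inequality to $\chi(g-\bar g)$, where $\chi$
equals one for $|z|\le\frac18$ and vanishes for $|z|\ge\frac14$. Together with
Poincar\'e's inequality on $\{|z|>\frac18\}$, this yields
$\operatorname{Var}(g)\le C\int|z|^2|\nabla g|^2$. Tensorizing with the usual
Poincar\'e inequality in $x$ and using~\eqref{eq:A}, we get
$\operatorname{Var}(f)\le C\int\nabla f\cdot\mathsf A\nabla f$ on $\T^{2d}$. The
energy identity then gives~\eqref{eq:gap}.
\end{proof}

The density of $Z_t$ at the origin will appear several times. We denote it by
\begin{equation}\label{eq:g}
g_t(w)=\int q_t\big(w,(y,0)\big)\dd y
=\E\int p_{0,t}(x,y)\,p_{0,t}(x+z,y)\dd y .
\end{equation}

\begin{corollary}\label{cor:positive}
We have $h>0$ and $\lambda_1>0>\lambda_d$. Moreover,
\begin{equation}\label{eq:sstar}
s_*=\frac d{2h}\ge\frac1{2\lambda_1}+\frac1{2|\lambda_d|}.
\end{equation}
\end{corollary}

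\begin{proof}
By~\eqref{eq:qbound}, the functions $q_1(w,\cdot)$ and $q_1(\cdot,w')$ have
squared $L^2$ norm at most $C\kappa^{-d/2}$. So~\eqref{eq:gap} gives
$\E[R_t]=g_t(x_0,0)\le1+C\kappa^{-d/2}e^{-\gamma t}$ for $t\ge2$. This is bounded
for $t=d\ell/(2\gamma)$, and Proposition~\ref{prop:lower} forces $h\ge\gamma$. The
exponents have sum zero. If $j$ of them are positive, then $h\le j\lambda_1$ and
$h\le(d-j)|\lambda_d|$, which gives~\eqref{eq:sstar}.
\end{proof}

We now find the time that two particles need to separate. The drift of $Z$ is
bounded by $C\jb Z$, and its diffusion matrix by $C\jb Z^2$. By It\^o's formula,
the drift and the diffusion coefficient of $\log\jb{Z_t}$ are bounded uniformly
in $\kappa$. Hence $L_T=\log(\jb{Z_T}/\jb{Z_0})$ satisfies
\begin{equation}\label{eq:L}
\E_w[L_T^2]\le CT^2,\qquad\E_w\big[e^{2|L_T|}\big]\le e^{CT}
\qquad\text{for }T\ge1.
\end{equation}

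\begin{lemma}\label{lem:drift}
For every $\theta>0$ there are $T\ge1$ and $\delta\in(0,1)$ such that
$\E_w[L_T]\ge(\lambda_1-\theta)T$ for all $\kappa$ and $w=(x,z)$ with
$\jb z\le\delta$.
\end{lemma}

\begin{proof}
Let $r=\jb z$, $T=1+\tau$, and let $\epsilon>0$ be small. On the block $[1,T]$,
apply~\eqref{eq:lin} to both particles with the base point $X_1$, taking the
shortest lift of $Z_1$. The difference of the lifted paths at time $T$ is
\[
V=JZ_1+\sqrt\kappa\,(G'-G)+\cE'-\cE,\qquad J=D\phi_{1,T}(X_1).
\]
Projecting on the leading left singular vector of $J$, we obtain
\[
|V|\ge r\norm J\,|e\cdot Z_1/r+b|-|\cE|-|\cE'| .
\]
Here the unit vector $e$ and the number $b$ depend only on $X_1$ and on the noises
after time $1$. By~\eqref{eq:qbound}, the density of $(X_1,Z_1/r)$ is bounded by
$C$. By~\eqref{eq:L}, $\E|Z_1/r|^2\le C$. So for all $a,M>0$,
\[
\P(|e\cdot Z_1/r+b|\le a)\le CaM^{d-1}+CM^{-2}.
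\]

First choose $a>0$ so that this probability is at most $\epsilon$. Then choose
$\tau$ so large that $ae^{(\lambda_1-\epsilon)\tau}-1\ge e^{(\lambda_1-2\epsilon)T}$,
and that the conclusions of Lemmas~\ref{lem:block} and~\ref{lem:regular} hold for
both particles with probability at least $1-\epsilon$. Finally choose $\delta$ so
small that, with probability at least $1-\epsilon$,
\[
e^{K\tau}(2\kappa+|Z_1|^2)\le r,\qquad e^{K\tau}(|Z_1|+2\sqrt\kappa)\le\tfrac14 .
\]
Outside an event of probability $3\epsilon$, we then have
$re^{(\lambda_1-2\epsilon)T}\le|V|\le\frac14$. In that case $|Z_T|=|V|$, and so
$L_T\ge(\lambda_1-2\epsilon)T$. By~\eqref{eq:L},
\[
\E_w[L_T]\ge(1-3\epsilon)(\lambda_1-2\epsilon)T-C\sqrt\epsilon\,T .\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:two}
For every $s>1/(2\lambda_1)$ there is $\beta>0$ such that, for small $\kappa$,
\[
\sup_w\norm{q_t(w,\cdot)-1}_{L^1}\le\kappa^\beta\qquad\text{for all }t\ge s\ell .
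\]
The same holds for $q^*_t$ if $s>1/(2|\lambda_d|)$.
\end{proposition}

\begin{proof}
Choose $s'\in(0,s)$ and $\theta>0$ with $(\lambda_1-2\theta)s'>\frac12$, and take
$T,\delta$ from Lemma~\ref{lem:drift}. By~\eqref{eq:L}, there is a small
$\alpha>0$ such that, whenever $\jb z\le\delta$,
\[
\E_w\big[e^{-\alpha L_T}\big]\le1-\alpha(\lambda_1-\theta)T+e^{CT}\alpha^2
\le e^{-\alpha(\lambda_1-2\theta)T}.
\]
Let $S$ be the first time in $\{0,T,2T,\dots\}$ with $\jb{Z_S}>\delta$. The
Markov property gives
\[
\P_w(S>nT)\le\E_w\big[\jb{Z_{nT}}^{-\alpha}\one_{S>nT}\big]
\le\kappa^{-\alpha/2}e^{-\alpha(\lambda_1-2\theta)nT}.
\]
Thus $\P_w(S>s'\ell)$ is bounded by a positive power of $\kappa$. Restart at time
$S$ and use Lemma~\ref{lem:kernel}. This gives
\[
\norm{q_t(w,\cdot)-1}_{L^1}\le2\,\P_w(S>s'\ell)+C\delta^{-d}e^{-\gamma(t-s'\ell)},
\]
which proves the first claim. The second claim is the first one for the reversed
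system.
\end{proof}

\section{Upper bound on the relative entropy}\label{sec:upper}

Fix $s>0$ and put $t=s\ell$. Both particles now start at $x_0$. We define a new
law $\hP$ for $(W,B,B')$. The pair $(W,B)$ keeps its law. Given $(W,B)$, we draw
$B'$ from the conditional law of $B$ given $(W,X_t)$.

Under $\hP$ we have $Z_0=Z_t=0$. Each of the pairs $(W,B)$ and $(W,B')$ has its
original law. Hence Remark~\ref{rem:blocks} applies to each particle, provided
the base points are taken on its own path. The next formula links $\hP$ to the
law $\P$, under which $B$ and $B'$ are independent.

\begin{lemma}\label{lem:bridge}
Let $t'<t$, and let $A$ be an event determined by $W$ and by the restrictions of
$B,B'$ to $[0,t']$. Then
\[
\hE[R_t\one_A]=\E\Big[\one_A\int p_{t',t}(X_{t'},y)\,p_{t',t}(X'_{t'},y)\dd y\Big].
\]
\end{lemma}

\begin{proof}
Given $W$ and $X_t=y$, the restrictions of $B$ and $B'$ are independent under
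$\hP$. By Bayes' formula, their densities with respect to Wiener measure are
$p_{t',t}(X_{t'},y)/\rho_t(y)$ and $p_{t',t}(X'_{t'},y)/\rho_t(y)$. Multiply by
$R_t=\rho_t(y)$ and integrate against $\rho_t(y)\dd y$.
\end{proof}

For an integer $m\ge\max(2,16Ks)$ we set
\[
\sigma=t/m,\qquad\Theta=e^{2K\sigma}=\kappa^{-2Ks/m},\qquad
\cS=\Big\{\max_{0<j<m}|Z_{j\sigma}|\ge\Theta^{-4}\Big\}.
\]
Note that $\sqrt\kappa\le\Theta^{-4}$, and that $\Theta$ is a small power of
$1/\kappa$ when $m$ is large. The following lemma excludes excursions that turn
back at an intermediate distance.

\begin{lemma}[Dichotomy]\label{lem:dichotomy}
With high $\hP$-probability, either $\cS$ occurs or
$\max_{j\le m}|Z_{j\sigma}|\le\sqrt\kappa\,\Theta^5$.
\end{lemma}

\begin{proof}
Let $\epsilon=m^{-2}$. With high probability the following holds for all $0<j<m$.
The bounds~\eqref{eq:crude} are valid for both particles on the two blocks of
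lengths $\sigma$ and $2\sigma$ that start at $(j-1)\sigma$. Moreover, the base
point $X_{(j-1)\sigma}$ is $(2\sigma,\epsilon)$-regular. We work on this event,
outside $\cS$, with $\kappa$ small. Put $a_j=|Z_{j\sigma}|$, so that
$a_j<\Theta^{-4}$ for $0\le j\le m$.

Fix $0<j<m$, and let $v$ be the shortest lift of $Z_{(j-1)\sigma}$. For $i=1,2$,
let $v_i$ be the difference of the lifted paths a time $i\sigma$ later. Taylor's
formula and~\eqref{eq:crude} give
\begin{equation}\label{eq:vi}
|v_i-J_{i\sigma}v|\le\Theta(|v|^2+2\sqrt\kappa),\qquad
|v_i|\le2\Theta(|v|+\sqrt\kappa)<\tfrac12 .
\end{equation}
In particular, $|v_1|=a_j$ and $|v_2|=a_{j+1}$.

Suppose that $a_j>\sqrt\kappa\,\Theta^4$. The second bound in~\eqref{eq:vi} gives
$\sqrt\kappa\le4\Theta^{-3}|v|$. The first bound then gives
\[
|v_i-J_{i\sigma}v|\le9\Theta^{-2}|v|\le\tfrac12\Theta^{-1}|v|
\le\tfrac12|J_{i\sigma}v| .
\]
By~\eqref{eq:reg3}, we conclude that
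\[
a_j^2\le\tfrac92e^{2\epsilon\sigma}a_{j-1}a_{j+1}\le e^{3\epsilon\sigma}a_{j-1}a_{j+1}.
\]

Put $b_j=\log\max(a_j,\sqrt\kappa\,\Theta^4)$. We have just shown that
$2b_j\le b_{j-1}+b_{j+1}+3\epsilon\sigma$ if $a_j>\sqrt\kappa\,\Theta^4$, and this
inequality is trivial otherwise. So the sequence
$b_j-\frac32\epsilon\sigma j(m-j)$ is convex. It equals
$\log(\sqrt\kappa\,\Theta^4)$ at both ends, because $Z_0=Z_t=0$. Hence
$b_j\le\log(\sqrt\kappa\,\Theta^4)+\sigma\le\log(\sqrt\kappa\,\Theta^5)$ for all
$j$.
\end{proof}

We now estimate the contribution of each alternative to $R_t$.

\begin{lemma}[Close pairs]\label{lem:close}
For every $\theta>0$ there is an integer $n$ with the following property. For
every sufficiently large multiple $m$ of $n$, there is an event $\cT$ such that
$\hP(\cS\cup\cT)\to1$ and, for small $\kappa$,
\[
\hE[R_t\one_\cT]\le\exp\big((\tfrac d2-hs+\theta)\ell\big).
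\]
\end{lemma}

\begin{proof}
Let $n\ge4Ks$, $\tau=t/n$ and $\epsilon>0$. On the block $[j\tau,(j+1)\tau]$ we
linearize $X'$ at the base point $X'_{j\tau}$. Let $\cT_j$ be the event that this
point is $(\tau,\epsilon)$-regular, that~\eqref{eq:crude} and~\eqref{eq:error}
hold for $X'$, and that $|Z_{(j+1)\tau}|\le\sqrt\kappa\,\Theta^5$. Put
$\cT=\bigcap_{j=0}^{n-2}\cT_j$. Since $n$ divides $m$,
Lemma~\ref{lem:dichotomy} gives $\hP(\cS\cup\cT)\to1$.

We estimate $\P(\cT)$. Condition on $W$, on $B$, and on $B'$ up to time $j\tau$.
Under $\P$, the vector $\sqrt\kappa\,G'$ is then Gaussian. If the base point is
regular, its density is at most $\kappa^{-d/2}e^{-(h-\epsilon)\tau}$
by~\eqref{eq:reg2}. On $\cT_j$ we have $|\cE'|\le\sqrt\kappa$ and
$|\sqrt\kappa\,G'|\le2\kappa^{1/4}<\frac12$. Moreover, $\sqrt\kappa\,G'$ lies
within $2\sqrt\kappa\,\Theta^5$ of the known point
\[
X_{(j+1)\tau}-\phi_{j\tau,(j+1)\tau}(X'_{j\tau})\pmod{\Z^d}.
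\]
This confines it to a set of volume at most $C\kappa^{d/2}\Theta^{5d}$. So the
conditional probability of $\cT_j$ is at most
$C\Theta^{5d}e^{-(h-\epsilon)\tau}$.

Apply Lemma~\ref{lem:bridge} with $t'=t-\tau$, and bound the integral there
by~\eqref{eq:nash}. We obtain
\begin{align*}
\hE[R_t\one_\cT]&\le C\kappa^{-d/2}\big(C\Theta^{5d}e^{-(h-\epsilon)\tau}\big)^{n-1}\\
&\le C^n\exp\Big(\Big(\frac d2-hs+\frac{hs}n+\epsilon s+\frac{10dKsn}m\Big)\ell\Big).
\end{align*}
Choose $\epsilon$ small, then $n$ large, and then $m$ large.
\end{proof}

\begin{lemma}[Separated pairs]\label{lem:far}
For small $\kappa$ we have $\hE[R_t\one_\cS]\le C\Theta^{4d}$. If $s>s_*$, there
is an integer $n'$ such that, for every sufficiently large multiple $m$ of $n'$,
\[
\limsup_{\kappa\to0}\hE[R_t\one_\cS]\le1 .
\]
\end{lemma}

\begin{proof}
Put $r=\Theta^{-4}$, and let $S$ be the first multiple of $\sigma$ with
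$|Z_S|\ge r$. Apply Lemma~\ref{lem:bridge} to each event $\{S=j\sigma\}$, with
$t'=j\sigma$. By~\eqref{eq:g} and independence of increments,
\begin{equation}\label{eq:far}
\hE[R_t\one_\cS]=\E\big[g_{t-S}(X_S,Z_S)\one_{S<t}\big].
\end{equation}
By~\eqref{eq:qbound}, the integrand is at most $Cr^{-d}$. This is the first
claim.

Let $s>s_*$. By~\eqref{eq:sstar}, there are rational multiples $s_1,s_2$ of $s$
with
\[
\frac1{2\lambda_1}<s_1<s_2<s-\frac1{2|\lambda_d|}.
\]
Let $n'$ be a common denominator of $s_1/s$ and $s_2/s$. Then $s_1\ell$ and
$s_2\ell$ are multiples of $\sigma$. Proposition~\ref{prop:two} provides
$\beta>0$, independent of $m$, that works for $q$ from time $s_1\ell$ on and for
$q^*$ from time $(s-s_2)\ell-1$ on.

If $|z|\ge r$ and $t'\ge(s-s_2)\ell$, then
\[
g_{t'}(w)-1=\iint q_1(w,w')\big(q^*_{t'-1}((y,0),w')-1\big)\dd w'\dd y
\le Cr^{-d}\kappa^\beta .
\]
So the event $\{S\le s_2\ell\}$ contributes at most $1+Cr^{-d}\kappa^\beta$
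to~\eqref{eq:far}.

On $\{S>s_2\ell\}$, the pair lies in $F=\{(x,z):|z|<r\}$ at both times $s_1\ell$
and $s_2\ell$. Proposition~\ref{prop:two} and~\eqref{eq:gap} give
\[
\P(S>s_2\ell)\le\kappa^\beta+\int_FP_{(s_2-s_1)\ell}\one_F
\le\kappa^\beta+|F|^2+|F|\,\kappa^{\gamma(s_2-s_1)}.
\]
Since $|F|\le Cr^d$, we arrive at
\[
\hE[R_t\one_\cS]\le1+C\big(r^{-d}\kappa^\beta+r^d+\kappa^{\gamma(s_2-s_1)}\big).
\]
As $r=\kappa^{8Ks/m}$, the right-hand side tends to one if $8dKs/m<\beta$.
\end{proof}

We can now identify the conditional relative entropy.

\begin{theorem}\label{thm:entropy}
Under Assumption~\ref{ass}, for every $s>0$ and as $\kappa\to0$,
\[
\frac{\log\rho_{s\ell}(X_{s\ell})}{\ell}\longrightarrow\Big(\frac d2-hs\Big)_+
\quad\text{and}\quad
\frac{\cH(\rho_{s\ell})}{\ell}\longrightarrow\Big(\frac d2-hs\Big)_+
\quad\text{in }L^1(\P).
\]
\end{theorem}

\begin{proof}
Let $a=(\frac d2-hs)_+$ and $\theta>0$. For a suitable $m$,
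Lemmas~\ref{lem:close} and~\ref{lem:far} give $\hP(\cS\cup\cT)\to1$ and
$\hE[R_t\one_{\cS\cup\cT}]\le2e^{(a+\theta)\ell}$. The law of $R_t$ is the same
under $\P$ and $\hP$. By Markov's inequality, $\log R_t\le(a+2\theta)\ell$ with
high probability.

By~\eqref{eq:R}, we have $\P(\log R_t\le-b)\le e^{-b}$ for all $b>0$. Together
with Proposition~\ref{prop:lower}, this gives $\log R_t\ge(a-\theta)\ell$ with
high probability. The same tail bound and~\eqref{eq:nash} show that
$\ell^{-1}\log R_t$ is uniformly integrable. This proves the first limit. The
second follows by conditioning on $W$.
\end{proof}

Combining the theorem with~\eqref{eq:dissipation}, we find that the rate of
entropy production does not vanish with $\kappa$.

\begin{corollary}\label{cor:fisher}
For $0<s_1<s_2\le s_*$ and as $\kappa\to0$,
\[
\frac1{(s_2-s_1)\ell}\int_{s_1\ell}^{s_2\ell}\kappa\,\cI(\rho_t)\dd t
\longrightarrow h\qquad\text{in }L^1(\P).
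\]
\end{corollary}

\section{Cutoff}\label{sec:cutoff}

An entropy of size $o(\ell)$ does not by itself imply mixing. To pass to total
variation we use the exact constant in Lemma~\ref{lem:far}.

\begin{theorem}\label{thm:cutoff}
Under Assumption~\ref{ass}, uniformly in $x_0$,
\[
\lim_{\kappa\to0}\E[\TV(\rho_{s\ell})]=
\begin{cases}1,&0<s<s_*,\\0,&s>s_*.\end{cases}
\]
Consequently, for every $\delta\in(0,1)$, the mixing time
$t_{\mathrm{mix}}(\delta)=\inf\{t>0:\TV(\rho_t)\le\delta\}$ satisfies
\[
\frac{t_{\mathrm{mix}}(\delta)}{\log(1/\kappa)}\longrightarrow
\frac{d}{2\sum_i\max(\lambda_i,0)}\qquad\text{in probability}.
\]
\end{theorem}

\begin{proof}
Let $t=s\ell$. If $s<s_*$, then $R_t\to\infty$ in probability by
Proposition~\ref{prop:lower}, and the claim follows from~\eqref{eq:R}.

Let $s>s_*$ and $0<\theta<hs-\frac d2$. Choose a large multiple $m$ of $nn'$, so
that Lemmas~\ref{lem:close} and~\ref{lem:far} both apply. By the Cauchy--Schwarz
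inequality and~\eqref{eq:R},
\[
\hP(\cT)^2\le\hE[R_t\one_\cT]\;\hE[1/R_t]\longrightarrow0 .
\]
Hence $\hP(\cS)\to1$, and
\[
0\le\hE\big[(R_t+1/R_t-2)\one_\cS\big]\le\hE[R_t\one_\cS]+1-2\,\hP(\cS)\le o(1).
\]
So $R_t\to1$ in probability, and the claim follows from~\eqref{eq:R} again.
Finally, $\TV(\rho_t)$ is nonincreasing in $t$, because the kernels $p_{s,t}$
preserve the uniform law. This gives the statement on the mixing time.
\end{proof}

For an initial datum that does not depend on $\kappa$ and lies in $L^2$, only the
separation of two particles matters.

\begin{theorem}\label{thm:fixed}
Let $f\in L^2(\T^d)$ have mean zero, and let $f_t=\int p_{0,t}(x,\cdot)f(x)\dd x$
be the solution of~\eqref{eq:spde} that starts from $f$. As $\kappa\to0$, in
probability,
\[
\norm{f_{s\ell}}_{L^2}\longrightarrow
\begin{cases}\norm f_{L^2},&0<s<1/(2|\lambda_d|),\\0,&s>1/(2|\lambda_d|).\end{cases}
\]
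\end{theorem}

\begin{proof}
The map $f\mapsto f_t$ is a contraction in $L^2$. So we may assume that $f$ is
continuous, and it suffices to find the limit of $\E\norm{f_t}_{L^2}^2$ for
$t=s\ell$. By~\eqref{eq:q},
\begin{equation}\label{eq:energy}
\E\norm{f_t}_{L^2}^2=\int\E^*_{(y,0)}\big[f(X_t)f(X_t+Z_t)\big]\dd y,
\end{equation}
where $\E^*$ refers to the reversed system. Its top exponent is
$\lambda=|\lambda_d|$. If $s>1/(2\lambda)$, then~\eqref{eq:energy} is at most
$\kappa^\beta\norm f_{L^\infty}^2$ by Proposition~\ref{prop:two}.

If $s<1/(2\lambda)$, choose $\epsilon$ and $n$ with
$(\lambda+3\epsilon+K/n)s<\frac12$. Put $\tau=t/n$ and
$r_j=\sqrt\kappa+|Z_{j\tau}|$. On each block, linearize both particles of the
reversed system at $X_{j\tau}$. By~\eqref{eq:error} and~\eqref{eq:reg1}, with
high probability and for all $j<n$,
\[
r_{j+1}\le4e^{(\lambda+2\epsilon)\tau}r_j+2e^{K\tau}r_j^2 .
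\]
By induction, $r_j\le\sqrt\kappa\,e^{(\lambda+3\epsilon)j\tau}\le e^{-K\tau}$ for
all $j\le n$. So $Z_t\to0$ in probability, uniformly in $y$. Since $X_t$ is
uniform when $y$ is, \eqref{eq:energy} tends to $\norm f_{L^2}^2$.
\end{proof}

\begin{remark}
If $d=2$, then $h=|\lambda_d|$. The same holds if $d=3$ and $u=0$, because the
system then equals its reversal and $\lambda_2=0$. In these cases the cutoff time
in Theorem~\ref{thm:cutoff} is $d$ times the one in Theorem~\ref{thm:fixed}.

In Theorem~\ref{thm:cutoff} the point $x_0$ is arbitrary, but it is chosen before
the noise. We make no claim about the worst starting point for a given
realization of $W$, nor about the width of the cutoff window.
\end{remark}

\appendix
\section{The Kraichnan model}

For $k\in\Z^d\setminus\{0\}$, let $(e_{k,i})_{i<d}$ be an orthonormal basis of
$k^\perp$. The smooth Kraichnan model consists of the fields
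\[
a_k\cos(2\pi k\cdot x)\,e_{k,i},\qquad a_k\sin(2\pi k\cdot x)\,e_{k,i},
\]
where the real amplitudes $a_k$ decay faster than any power of $|k|$.

\begin{lemma}\label{lem:kraichnan}
If $a_k\ne0$ for $0<|k|_\infty\le2$, then Assumption~\ref{ass} holds for every
smooth divergence-free field $u$.
\end{lemma}

\begin{proof}
Only~\eqref{eq:ell} needs a proof. Let $\Pi_k$ be the orthogonal projection on
$k^\perp$, and put $\omega_k=e^{2\pi\mathrm ik\cdot z}$. The mode $k$ contributes
$a_k^2|\Pi_k\xi+(\omega_k-1)\Pi_k\zeta|^2$ to the left-hand side
of~\eqref{eq:ell}. The complex vectors that appear here for $k$ and $2k$ differ
by $\omega_k(\omega_k-1)\Pi_k\zeta$. Hence the left-hand side is at least
\[
c\big(|\Pi_k\xi|^2+|\omega_k-1|^2|\Pi_k\zeta|^2\big)
\qquad\text{whenever }|k|_\infty=1 .
\]
Choose a coordinate vector $k$ with $|\omega_k-1|\ge c|z|$, and another
coordinate vector $j$. Since $\omega_{k+j}=\omega_k\omega_j$, some
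$k'\in\{j,k+j\}$ satisfies $|\omega_{k'}-1|\ge\frac12|\omega_k-1|$. The vectors
$k$ and $k'$ are not parallel, so $|\Pi_kv|^2+|\Pi_{k'}v|^2\ge c|v|^2$ for all
$v$. Adding the bounds for $k$ and $k'$ gives~\eqref{eq:ell}.
\end{proof}

\end{document}
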